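\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Av}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\fq}{\mathfrak q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Zaremba Multiplicities Beyond the Square Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

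\begin{abstract}
For every large fixed $A$, the number of reduced fractions with denominator $d$ and partial quotients at most $A$ satisfies its conjectured asymptotic formula, apart from $O(N^{1/2-\kappa})$ integers $d\le N$. Here $\kappa>0$ is absolute.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{History of the Problem}
Fix $A\ge2$. Let $r(d)$ be the \textbf{multiplicity} of $d$, the number of reduced fractions
\[
b/d=[a_1,\dots,a_k],\qquad 1\le a_i\le A,\quad a_k\ge2 .
\]
Let $\delta=\delta_A$ be the Hausdorff dimension of the set of irrationals with partial quotients at most $A$. Hensley \cite{Hen90,Hen92} (see also \cite{Lal,Val}) showed that $\delta_A\to1$ as $A\to\infty$, and that
\begin{equation}\label{eq:hensley}
\sum_{d\le N}r(d)\sim C_AN^{2\delta},\qquad C_A>0 .
\end{equation}
Zaremba \cite{Zar} conjectured that, for some $A$, one has $r(d)>0$ for all $d\ge2$. The circle method predicts the size of $r(d)$ as well, see \cite{Kon}.

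\begin{conjecture}\label{conj}
If $A$ is large enough, then as $d\to\infty$,
\begin{equation}\label{eq:asymp}
r(d)\sim 2\delta\,\zeta(2)\,C_A\,\frac{\varphi(d)}{d}\,d^{2\delta-1}.
\end{equation}
\end{conjecture}

Bourgain and Kontorovich \cite{BK} proved that $r(d)\gg d^{2\delta-1.001}$ for almost all $d$ when $A\ge50$. Using also ideas of Frolenkov and Kan \cite{FK}, Huang obtained the following. We state it for the alphabets $\{1,\dots,A\}$, where every integer is admissible.

\begin{theorem}[Huang \cite{Hua}]\label{thm:huang}
Let $\delta>5/6$ and $\eps>0$. Then $r(d)\gg N^{2\delta-1-\eps}$ for all but $O(Ne^{-c\sqrt{\log N}})$ integers $d\in[N/2,N]$.
\end{theorem}

Kan \cite{Kan} has since lowered the dimension needed for a density one statement to $(\sqrt{40}-4)/3$. The counting theorem of Magee, Oh and Winter \cite{MOW} reduces the number of exceptions to $O(N^{1-c})$, with a small $c>0$. In 2026, Shkredov \cite{Shk} and Zhang \cite{Zha} announced Zaremba's conjecture itself for a very large $A$. Their work does not determine the order of $r(d)$, see \cite[Problem 37]{Shk}, and is not used here.

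We sharpen both the multiplicity and the exceptional set in Theorem \ref{thm:huang} when $A$ is large.

\begin{theorem}\label{thm:main}
There are absolute constants $A_0$ and $\kappa>0$ with the following property. For every $A\ge A_0$ there is a set $\mathfrak E\subset\mathbb N$ with
\[
\#(\mathfrak E\cap[1,N])\ll_A N^{1/2-\kappa}
\]
such that \eqref{eq:asymp} holds as $d\to\infty$ outside $\mathfrak E$.
\end{theorem}

Since the exponent is less than $1/2$, the next statement is immediate.

\begin{corollary}
Let $A\ge A_0$. Then \eqref{eq:asymp} holds for almost all values of any integer quadratic polynomial with positive leading coefficient, such as $n^2$ or $n^2+1$. It also holds for all but $o(\sqrt N)$ integers in every interval $[N,N+\sqrt N]$.
\end{corollary}

\begin{remark}
The exponent $1/2$ is a natural barrier. Rickards and Stange \cite{RS} found semigroup orbits of dimension above $1/2$ that miss every square, although no congruence excludes the squares. The cause is quadratic reciprocity. To pass $1/2$ one has to rule out such obstructions, which is the purpose of Theorem \ref{thm:char} below.
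\end{remark}

\begin{remark}
We do not remove $\mathfrak E$, so Conjecture \ref{conj} remains open. Nor do we lower the dimension threshold: $A_0$ is large, and we have not computed $A_0$ or $\kappa$.
\end{remark}

\subsection{Theorem \ref{thm:main}: Sketch of Proof}
Let $N$ be large and $T=\lfloor N^\kappa\rfloor$. The constant $\kappa\le10^{-9}$ is chosen in \S\ref{sec:pairs}. Fix a smooth function $\Upsilon\ge0$ supported in $[-1,1]$, with integral $1$. For $N\le d\le2N$ put
\[
\Upsilon_d(u)=\frac{T^4}{u}\,\Upsilon\Big(T^4\log\frac ud\Big)\quad(u>0),
\qquad
\cM_N(d)=\zeta(2)\frac{\varphi(d)}d\sum_n r(n)\Upsilon_d(n),
\]
with $\Upsilon_d(u)=0$ for $u\le0$. Write $r(d)=\cM_N(d)+\cE_N(d)$. For $A$ large we prove two estimates.

\begin{theorem}\label{thm:M}
Uniformly for $N\le d\le2N$, the main term $\cM_N(d)$ is asymptotic to the right side of \eqref{eq:asymp}.
\end{theorem}

\begin{theorem}\label{thm:E}
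Let $E_0$ be a set of at least $N^{1/2}T^{-5}$ integers in a subinterval of $[N,2N]$ of length $N/T^4$. Then some nonempty $E\subset E_0$ satisfies
\[
\sum_{d\in E}\cE_N(d)\ll |E|\,N\,T^{-1/3}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $N$ run over powers of $2$. Put $d\in[N,2N)$ in $\mathfrak E$ if $|\cE_N(d)|>NT^{-1/4}$. For large $N$, Theorem \ref{thm:E} shows that each of the $T^4$ subintervals contains fewer than $N^{1/2}T^{-5}$ such $d$ with a given sign of $\cE_N(d)$. This bounds $\mathfrak E$. Take $A_0$ so large that $2(1-\delta)<\kappa/4$. Then $NT^{-1/4}=o(\varphi(d)d^{2\delta-2})$, and Theorem \ref{thm:M} gives \eqref{eq:asymp} outside $\mathfrak E$.
\end{proof}

To prove Theorem \ref{thm:E}, we cut a continued fraction in two, so that $d=\ip xy$. As in \cite{BK}, Cauchy--Schwarz lets $y$ range over all primitive vectors. We then open the square as in Linnik's dispersion method. Two vectors $x,x'$ have a determinant $D$ and a ratio $c \bmod D$, and we must count $d,d'\in E$ with $d'\equiv cd\pmod D$. The diagonal forces $D$ to be of size at least $N/|E|$. So when $|E|<\sqrt N$, the set $E$ cannot be equidistributed modulo $D$, and the cancellation must come from $c$. We need it for every character modulo $D$.

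For this we replace $c$ by $m_1m_2c$, with small primes $m_1,m_2$, and remove the character by Cauchy--Schwarz, in the spirit of \cite{Kat,BSZ}. What remains is a correlation of four dilates of one function, summed over fractions. With Lebesgue measure in place of the fractions, it is small by Parseval. A transfer operator with a small hole lets us pass from one measure to the other. This step needs $A$ to be large.

We prove Theorem \ref{thm:M} in \S\ref{sec:main}. The operator is studied in \S\ref{sec:op}, and the character sums in \S\ref{sec:char} and \S\ref{sec:pairs}. Theorem \ref{thm:E} is proved in \S\ref{sec:disp}.

\section{Preliminaries}
Implied constants may depend on $A$ and on an arbitrarily small $\eps>0$, except in \S\ref{sec:op} and Lemma \ref{lem:hole}, where they are absolute. The symbol $\Av$ denotes a uniform average.

\subsection{Words and Convergents}
We identify a word $w=(a_1,\dots,a_k)$ of positive integers with the matrix
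\[
w=\gamma_{a_1}\cdots\gamma_{a_k}=\begin{pmatrix}p_w'&p_w\\ q_w'&q_w\end{pmatrix},
\qquad \gamma_a=\begin{pmatrix}0&1\\1&a\end{pmatrix},
\]
and with its M\"obius map. Put $I_w=w([0,1])$. Then
\[
|w'(x)|=(q_w'x+q_w)^{-2},\qquad \tfrac12q_w^{-2}\le|I_w|\le\min(q_w^{-2},2^{-k}),\qquad q_uq_w\le q_{uw}\le2q_uq_w .
\]
Also $q_w'/q_w=[a_k,\dots,a_1]$. By \eqref{eq:hensley}, there are $O(R^{2\delta})$ words with letters at most $A$ and $q_w\le R$.

Convergents of a rational number refer to its expansion with last partial quotient at least $2$. Suppose that
\begin{equation}\label{eq:HW}
\xi=\frac{tp+p'}{tq+q'},\qquad |pq'-p'q|=1,\quad 0<q'<q,\quad t>1 .
\end{equation}
Then $p'/q'$ and $p/q$ are consecutive convergents of $\xi$, and $t$ is the complete quotient following $p/q$ \cite[Theorem 172]{HW}.

Call a convergent \textbf{bad} if it is followed by a complete quotient $t\ge A+1$. We also use a second convention, with $t>A+1$, and all arguments apply to both. A rational number in $(0,1)$ has two expansions. The shorter one has all letters at most $A$ exactly when no convergent is bad in the first sense. The same holds for the longer one in the second sense.

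\subsection{Lattices and Expansion}
In a sublattice of $\Z^2$ of index $q$, two nonparallel vectors have determinant at least $q$ in absolute value. Comparing directions gives
\begin{equation}\label{eq:lattice}
\#\{v\text{ in the sublattice}:\ \gcd(v_1,v_2)=1,\ |v|\le R\}\ll R^2/q+1 .
\end{equation}

Let $S=\mathbb P^1(\Z/\fq\Z)$, written as row vectors, with $\mathrm{GL}_2(\Z)$ acting on the right. Selberg's $3/16$ theorem has the following consequence, see \cite[\S4.4]{Lub}. For a fixed finite generating set $\Sigma$ of $\mathrm{SL}_2(\Z)$, uniformly in $\fq$ and $f:S\to\mathbb C$,
\begin{equation}\label{eq:selberg}
\Av_s|f(s)-\Av f|^2\ll\sum_{\gamma\in\Sigma}\Av_s|f(s\gamma)-f(s)|^2 .
\end{equation}

\section{Main Term Analysis: Proof of Theorem \ref{thm:M}}\label{sec:main}
Assume $\delta\ge3/4$. Fix a smooth $W$, compactly supported in $(0,\infty)$, with $W(u)=1/u$ on $[1/3,3]$. Put $\mathcal S(t)=\sum_n r(n)W(n/d)(n/d)^{it}$.

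\begin{lemma}\label{lem:S}
For $|t|\le N^{1/100}$ we have $\mathcal S(t)\ll N^{2\delta}(1+|t|)^{-2}$.
\end{lemma}

\begin{proof}
We iterate the elementary form of the fractal uncertainty principle, cf.\ \cite{DZ}. We may assume $t\ge2$. Let $\mathcal U$ be the set of words with letters at most $A$ and $q_u'<t^2\le q_u$, so that $|\mathcal U|\ll t^{4\delta}$. Put $\xi_u=p_u/q_u$ and $\omega_u=q'_u/q_u$. An interval of length $1/t$ contains $O(t^{3\delta})$ of the $\xi_u$, because it leaves $O(1)$ choices for a prefix with denominator $\asymp\sqrt t$. By reversal, the same holds for the $\omega_u$.

For $t'\asymp t$, the matrix $\big((1+\omega_u\xi_v)^{it'}\big)_{u,v\in\mathcal U}$ has norm $O(t^{1/2+3\delta})$. Indeed, let $G(\xi)=\sum a_u(1+\omega_u\xi)^{it'}$. Integration by parts against a smooth cutoff gives
\[
\int_0^1\big(|G|^2+t^{-2}|G'|^2\big)\ll\sum_{u,u'}\frac{|a_ua_{u'}|}{(1+t|\omega_u-\omega_{u'}|)^2}\ll t^{3\delta}\sum|a_u|^2 .
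\]
By Gallagher's inequality, $\sum_v|G(\xi_v)|^2$ is $O(t^{1+3\delta})$ times this integral.

Each word counted by $\mathcal S(t)$ is uniquely $u_1\cdots u_9u_{10}$ with $u_1,\dots,u_9\in\mathcal U$. There are $O(N^{2\delta}t^{-36\delta})$ choices of $u_{10}$. The denominator $n$ satisfies
\[
\log n=\sum_{i\le10}\log q_{u_i}+\sum_{i\le9}\log(1+\omega_{u_i}\xi_{u_{i+1}})+O(t^{-4}).
\]
Remove $W$ by Mellin inversion. Up to an error $O(N^{2\delta}t^{-2})$, this replaces $t$ by $t'\in[t/2,3t/2]$, and we may drop the term $O(t^{-4})$. For fixed $u_{10}$, the sum over $u_1,\dots,u_9$ involves eight copies of the matrix above. So it is $\ll t^{4\delta}t^{8(1/2+3\delta)}\le t^{36\delta-2}$.
\end{proof}

For $Y\ge1$, Fourier inversion gives
\[
\sum_n r(n)\frac Yn\Upsilon\Big(Y\log\frac nd\Big)=\frac1{2\pi d}\int_\R\widehat\Upsilon(t/Y)\,\mathcal S(t)\,dt .
\]
For $Y\le T^4$, the range $|t|>N^{1/100}$ is negligible. By Lemma \ref{lem:S}, the values at $T^4$ and at a fixed $Y$ differ by $O(N^{2\delta-1}Y^{-1/2})$. For fixed $Y$, partial summation in \eqref{eq:hensley} evaluates the left side as $(2\delta C_A+O(1/Y)+o(1))d^{2\delta-1}$. Letting $Y\to\infty$ proves Theorem \ref{thm:M}. \qed

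\section{Setup for Error Term Analysis: An Operator with a Hole}\label{sec:op}
Give $[0,1]\times S$ the product of Lebesgue measure and the uniform probability. For a function $f$ on this space, let $\Var f$ be the $L^2$ norm in $s$ of the total variation of $f(\cdot,s)$. Let $\rho(x)=1/((1+x)\log2)$. Define
\[
\cL f(x,s)=\sum_{a\ge1}|\gamma_a'(x)|\,f(\gamma_ax,s\gamma_a^{-1}),\qquad \Pi f=\rho\int f .
\]
Thus $\cL$ is the transfer operator of the map $(\gamma_ax,s)\mapsto(x,s\gamma_a)$. Such congruence operators were studied in \cite{BGS,MOW}. We need bounds that lose no power of $\fq$, and that persist after opening a hole, as in \cite{KL}.

Suppose that for each word $w$ of length $\ell$ we are given $\phi_w:I_w\times S\to\{0,1\}$. Together these define a function $\phi$ almost everywhere. Put
\[
\cK f(x,s)=\sum_{|w|=\ell}|w'(x)|\,(\phi_wf)(wx,sw^{-1}).
\]
We say that $(x,s)$ \textbf{survives $k$ blocks} if $\phi=1$ along its orbit at the times $0,\ell,\dots,(k-1)\ell$.

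\begin{lemma}\label{lem:LY}
If every $\phi_w(\cdot,s)$ has variation at most $J$, where $J\ge1$, then
\[
\Var(\cK f)\ll J\big(\|f\|_2+2^{-\ell/2}\Var f\big).
\]
\end{lemma}

\begin{proof}
Let $v_w(s)$ be the variation of $f(\cdot,s)$ on $I_w$. The term $w$ has variation $\ll J(|I_w|v_w+\int_{I_w}|f|\,dx)$, evaluated at $sw^{-1}$. Apply Minkowski's inequality in $s$. The integrals contribute at most $\|f\|_2$, and
\[
\sum_w|I_w|\,\|v_w\|_2\le\Big(\sum_w|I_w|^2\Big)^{1/2}\Big(\sum_w\|v_w\|_2^2\Big)^{1/2}\le2^{-\ell/2}\Var f .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:mix}
For an absolute $\theta>0$, we have $\|\cL^mf-\Pi f\|_2\ll e^{-\theta m}(\|f\|_2+\Var f)$.
\end{lemma}

\begin{proof}
Let $\int f=0$ and $\|f\|_2+\Var f\le1$. It suffices to show that $\|\cL^mf\|_2\to0$ uniformly in $f$ and $\fq$. For then, by Lemma \ref{lem:LY} with $\phi=1$, a fixed power of $\cL$ halves $\|f\|_2+\Var f$ on functions of mean zero.

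Put $f_j=\cL^jf/\rho$, so that $\Var f_j\ll1$. In $L^2(\rho)$, the passage from $f_j$ to $f_{j+k}$ is a conditional expectation. Hence the squared norm decreases, by
\[
\int_0^1\Av_s\sum_{|w|=k}\rho(wx)|w'(x)|\,\big|f_j(wx,sw^{-1})-f_{j+k}(x,s)\big|^2dx .
\]
For some $j\le m/2$ this is $O(k/m)$. Write $w=u\gamma$ with $|\gamma|=2$, and put $F_u(s)=f_j(u(0),su^{-1})$. Replacing $f_j(wx,sw^{-1})$ by $F_u(s\gamma^{-1})$ costs $O(2^{-k})$ in mean square. Comparing $\gamma=\gamma_1\gamma_1,\ \gamma_2\gamma_1,\ \gamma_1\gamma_2$, we get
\[
\sum_u|I_u|\,\Av_s|F_u(s\gamma)-F_u(s)|^2\ll \frac km+2^{-k}
\quad\text{for }\gamma=\begin{pmatrix}1&0\\1&1\end{pmatrix},\ \begin{pmatrix}0&1\\-1&2\end{pmatrix}.
\]
These two matrices generate $\mathrm{SL}_2(\Z)$. By \eqref{eq:selberg}, $\|f_j-\Av_sf_j\|_2^2\ll k/m+2^{-k}$. The function $\rho\,\Av_sf_j$ depends only on $x$, has mean zero, and has variation $O(1)$. By the Gauss--Kuzmin--L\'evy theorem for functions of bounded variation \cite[Chapter 2]{IK}, its image under $\cL^{m-j}$ tends to $0$ uniformly. Take $k=\lfloor\sqrt m\rfloor$.
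\end{proof}

From now on $\ell=\lceil C_1\log A\rceil$, where $C_1$ is absolute and so large that $e^{-\theta\ell},2^{-\ell/2}\le A^{-3}$. Put $\|f\|=\|f\|_2+A^{-2}\Var f$.

\begin{proposition}\label{prop:forget}
Let $A$ be large. Suppose that every $\phi_w(\cdot,s)$ has variation $O(A)$ and that $\int(1-\phi)\le A^{-1/3}$. Let $\Theta:[0,1]\times S\to[0,1]$ be measurable and equal to $1$ on the points that survive $k'$ blocks. Then for all $k\ge1$,
\[
\|\cK^kf\|\ll2^{k'}\Big(\Big|\int\Theta\,\cK^kf\Big|+A^{-k/13}\|f\|\Big).
\]
\end{proposition}

\begin{proof}
Lemma \ref{lem:LY} gives $A^{-2}\Var(\cK f-\Pi f)\ll A^{-1}\|f\|$, and Lemma \ref{lem:mix} gives $\|\cL^\ell f-\Pi f\|_2\ll A^{-1}\|f\|$. Let $e=\cL^\ell f-\cK f$. Then $|e|\le\cL^\ell|f|$ and $\|e\|_1\le A^{-1/6}\|f\|_2$. Applying Lemma \ref{lem:mix} to $|f|$, we obtain
\[
\|e\|_2^2\le\int|e|\,\cL^\ell|f|\ll\|e\|_1\|f\|_2+A^{-1}\|e\|_2\|f\| .
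\]
It follows that $\|\cK-\Pi\|\ll A^{-1/12}$.

Now $\Pi$ is a projection of rank one and norm $O(1)$. By perturbation theory, $\cK$ has a simple real eigenvalue $\lambda\ge1/2$, with an eigenfunction $h$ such that $\int h=1$ and $\|h\|\ll1$. Moreover $\cK^kf=ah+O(A^{-k/13}\|f\|)$ in norm, for a scalar $a=a(k,f)$. Since $\cK$ is positive, $h\ge0$. Therefore
\[
\int\Theta h\ge\int\cK^{k'}h=\lambda^{k'}\ge2^{-k'} .
\]
Integrating $\cK^kf$ against $\Theta$ gives the required bound for $a$.
\end{proof}

\section{Error Term Analysis: Character Sums}\label{sec:char}
Let $X$ be large. For $\xi\in\R$, consider the bad convergents of $\xi$ whose successor has denominator at least $X^{0.52}$. Let $q_*(\xi)$ be the least of their denominators, or $\infty$ if there are none. Define the $1$-periodic functions
\[
Z=\one_{q_*=\infty},\qquad Z_K=\varrho(q_*/K),\qquad\text{where }\varrho(u)=\min(1,\max(0,\log_2u)).
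\]
We also allow the \textbf{free case}, in which no convergent is declared bad and $Z=Z_K=1$.

\begin{theorem}\label{thm:char}
There is an absolute $\eta_0\in(0,10^{-3}]$ such that the following holds for $0<\eta\le\eta_0$ and $A\ge A_0(\eta)$. Let $V:\R/\Z\to[-1,1]$ be a step function with at most $X^{1.06}$ discontinuities. Suppose that $|\int_0^1VZ_K|\le X^{-\eta}$ for all $K>0$. Then for every integer $1\le g\le X^{3/4}$,
\[
\sum_{\substack{D\le X\\ g\mid D}}\ \max_{\chi\bmod D}\Big|\sum_{c\bmod D}\chi(c)\,(VZ)(c/D)\Big|\ll\frac{X^{2-\eta/5}}g .
\]
\end{theorem}

The proof occupies this section.

\subsection{Removing the Character}
Put $P=X^{6\eta_0}$. Let $\cP_1$ and $\cP_2$ be the sets of primes in $(P,2P]$ and $(2P,4P]$. For $m_i,m_i'\in\cP_i$, let $\tau$ be the list $(m_1m_2,m_1'm_2,m_1m_2',m_1'm_2')$. For a real function $G$ on a torus, define
\[
\Psi_G(\xi)=\Av_\tau\prod_{n\in\tau}G(n\xi)=\Av_{m_1,m_1'}\big|\Av_{m_2}G(m_1m_2\xi)G(m_1'm_2\xi)\big|^2\ge0 .
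\]
Only $O(1)$ of our primes divide a given $D\le X$. Substitute $m_1m_2c$ for $c$, average over $m_1,m_2$, and apply Cauchy--Schwarz twice. For every $\chi$ this gives
\begin{equation}\label{eq:box}
\Big|\sum_c\chi(c)(VZ)(c/D)\Big|\ll\sum_{(c,D)=1}\Psi_{VZ}(c/D)^{1/4}.
\end{equation}

\begin{lemma}\label{lem:dilate}
Let $F:\R/\Z\to[-1,1]$ have variation at most $X^3$, and suppose $|\int F|\le X^{-\eta}$. Then for every measurable $\mathcal B\subset[0,1]$,
\[
\Av_\tau\Big|\int_{\mathcal B}\prod_{n\in\tau}F(n\xi)\,d\xi\Big|\ll X^{-2\eta}.
\]
\end{lemma}

\begin{proof}
Let $G=F\otimes F$ on $(\R/\Z)^2$. The mean square of the integral is $\int_{\mathcal B^2}\Psi_G\le\int\Psi_G$. For distinct primes $m,m'$,
\[
\int G(m\,\cdot)G(m'\cdot)=\sum_{j\in\Z^2}\widehat G(m'j)\overline{\widehat G(mj)} .
\]
A vector $j\ne0$ is divisible by $O(\log2|j|)$ primes. The variation bound gives $\sum_{j\neq0}|\widehat G(j)|^2\log2|j|\ll\log X$. Hence
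\[
\Av_{m,m'\in\cP_i}\Big|\int G(m\,\cdot)G(m'\cdot)\Big|\le\Big(\int G\Big)^2+O(X^\eps/P).
\]
The same inequality holds with $G(m_1\cdot)G(m_1'\cdot)$ in place of $G$. Applying it to that function and then to $G$, we get $\int\Psi_G\ll X^{-4\eta}+X^\eps/P\ll X^{-4\eta}$.
\end{proof}

\subsection{Detecting Bad Convergents of a Dilate}
Fix $\tau$, and take $\fq=gm_1m_1'm_2m_2'$. The \textbf{state} of a word is the class of its bottom row in $S$. For $n\in\tau$ and $s\in S$, put
\[
\Lambda_n(s)=\{v\in\Z^2:sv\equiv0\bmod n\},\qquad \mathcal C=\{v:\ v_2>0,\ -\tfrac12\le v_1/v_2\le2\}.
\]
Call $v$ an \textbf{$n$-defect} of $(x,s)$ if $\Lambda_n(s)$ has a basis $v,v'\in\mathcal C$ such that
\[
x=\frac{tv_1+v_1'}{tv_2+v_2'}\quad\text{for some }t\ge A+1 .
\]
Under the second convention we ask for $t>A+1$. In the free case there are no defects. For given $v$ and $s$, these $x$ form at most two intervals, each ending at $v_1/v_2$, and they satisfy
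\begin{equation}\label{eq:near}
|x-v_1/v_2|\le n/(Av_2^2).
\end{equation}

Let $M$ be a word with state $s$ and $q_M\ge X^{0.55}$, and let $\xi=M(x)$ with $x\in[0,1]$. The rule $Mv=(p,nq)^{t}$ identifies $\Lambda_n(s)$ with $\Z^2$. For $v\in\mathcal C$ we have
\begin{equation}\label{eq:size}
nq=q_M'v_1+q_Mv_2\in[\tfrac12q_Mv_2,\ 3q_Mv_2].
\end{equation}

\begin{lemma}\label{lem:defect}
Every $n$-defect of $(x,s)$ gives a bad convergent $p/q$ of $n\xi$ with $q\ge X^{0.52}$. Conversely, let $q_*=q_*(n\xi)$ be finite, with $q_*\ge X^{0.52}$ and $nq_*^2\ge36Aq_M^2$. Then the convergent with denominator $q_*$ comes from an $n$-defect.
\end{lemma}

\begin{proof}
A defect gives $n\xi=(tp+p')/(tq+q')$ with $q'>0$ and $q\ge q_M/(2n)\ge X^{0.52}$. Reducing $q'$ modulo $q$ can only increase $t$, so \eqref{eq:HW} applies.

Conversely, let $p'/q'$ precede $p/q_*$. By minimality it is not bad, so $q_*\le(A+2)q'$. Hence $p/(nq_*)$ and $p'/(nq')$ lie within $1/(nq_*q')\le1/(18q_M^2)$ of $\xi$. They therefore lie in $M([-\frac12,2])$, and the corresponding vectors lie in $\mathcal C$.
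\end{proof}

For $|w|=\ell$ and $x\in I_w$, put $\phi_w(x,s)=0$ if, for some $n\in\tau$, the point $(x,s)$ has an $n$-defect with
\begin{equation}\label{eq:hole}
v_2^2\le576\,A\,n\,q_w^2 .
\end{equation}
Otherwise put $\phi_w(x,s)=1$.

\begin{lemma}\label{lem:hole}
For large $A$, these functions satisfy the hypotheses of Proposition \ref{prop:forget}.
\end{lemma}

\begin{proof}
The slopes $v_1/v_2$ of primitive vectors of $\Lambda_n(s)$ in $\mathcal C$ satisfying \eqref{eq:hole} are $\gg1/(Aq_w^2)$ apart. So $O(A)$ of them lie in $I_w$. The others remove only an initial and a final segment of $I_w$. This bounds the variation.

Since $\sum_w|I_w|\log q_w\ll\ell$, the $I_w$ with $q_w>e^{\sqrt A}$ have total length $O(\ell A^{-1/2})$. On the other cylinders, \eqref{eq:hole} gives $v_2\le R:=24\sqrt{An}\,e^{\sqrt A}$. If $v$ is primitive in $\Lambda_n(s)$, then $h=\gcd(v_1,v_2)$ is one of the four divisors of $n$. A given such $v$ lies in $\Lambda_n(s)$ for a proportion at most $h/n$ of the $s$. For given $h$ and $v_2$ there are $O(v_2/h)$ choices of $v_1$. By \eqref{eq:near}, the remaining part of the hole has measure
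\[
\ll\sum_{v_2\le R}\min\Big(\frac{v_2}n,\frac1{Av_2}\Big)\ll A^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:char}}
Call a word $u$ \textbf{good} if $q_u'<X^{0.55}\le q_u\le X^{0.57}$ and every function $V(m_1m_2\,\cdot)$, with $m_i\in\cP_i$, is constant on $I_u$. The good cylinders cover all of $[0,1]$ except for measure $O(X^{-0.02}+P^4X^{-0.04})$.

Put $k=\lfloor\log X/(300\ell)\rfloor$. Among words $w$ of length $k\ell$,
\[
\sum_{q_w>X^{0.02}}q_w^{-2}\le X^{-0.01}\zeta(3/2)^{k\ell}\le X^{-1/200}.
\]
Consider the open cylinders $I_{uw}$ with $u$ good and $q_w\le X^{0.02}$. Their complement consists of $O(X^{1.18})$ intervals of total length $O(X^{-1/200})$. Reduced fractions $c/D$ with $g\mid D$ and $D\le X$ are at least $g/X^2$ apart. So only $O(X^{2-1/200}/g)$ of them lie in this complement or have $D<X^{0.99}$. Each of the others equals $M(z)$, where $M=uw$ and $z=p_z/q_z\in(0,1)$ satisfies $X^{0.39}\le q_z\le X$. Moreover $X^{-2}\le D^{-2}=|M'(z)|q_z^{-2}$.

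By \eqref{eq:box}, H\"older's inequality and positivity, it now suffices to prove
\begin{equation}\label{eq:goal}
g\sum_{u,w,z}\one_{g\mid q_M'p_z+q_Mq_z}\,|M'(z)|\,q_z^{-2}\,\Psi_{VZ}(Mz)\ll X^{-4\eta/5}.
\end{equation}
Here $u$ is good, $w$ is any word of length $k\ell$, and $X^{0.39}\le q_z\le X$.

Fix $\tau$. Say that $\xi=M(x)$ is \textbf{alive} if $q_*(n\xi)>q_u$ for all $n\in\tau$, and the $k$ factors $\phi$ along $w$ equal $1$. Then
\begin{equation}\label{eq:alive}
\min_{n\in\tau}q_*(n\xi)>q_M\quad\Longrightarrow\quad\xi\text{ is alive}\quad\Longrightarrow\quad\min_{n\in\tau}n\,q_*(n\xi)^2\ge36Aq_M^2 .
\end{equation}
To see this, let $M_j$ be $u$ followed by the first $j$ blocks of $w$. A defect satisfying \eqref{eq:hole} after $M_j$ has $q\ll\sqrt{A/n}\,q_{M_{j+1}}$ by \eqref{eq:size}, so $q<q_M$. This gives the first implication. If the second failed, we would have $36Aq_{M_j}^2\le nq_*^2<36Aq_{M_{j+1}}^2$ for some $n$ and $j$. Lemma \ref{lem:defect} and \eqref{eq:size} would then give a defect satisfying \eqref{eq:hole}.

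Thus, when $\xi$ is alive, $q_*(n\xi)$ is the least $q$ arising from an $n$-defect of $(x,s)$, where $s$ is the state of $M$. In particular, $\prod_nZ(n\xi)=1$ exactly when $\xi$ is alive and $(x,s)$ has no defects.

Define
\[
f(x,s)=|S|\sum_{\substack{u\text{ good}\\ \text{with state }s}}|u'(x)|\prod_{n\in\tau}V(n\,u(x))\,\one_{q_*(n\,u(x))>q_u}.
\]
Each indicator has variation $O(P^2)$, by the first argument of Lemma \ref{lem:hole}, since $I_u$ contains $O(n)$ fractions $p/(nq)$ with $q\le q_u$. As $\fq\le X$, the bound \eqref{eq:lattice} gives $\|f\|\ll P^2X^\eps$. The term $\tau$ of \eqref{eq:goal} equals
\[
\Av_s\sum_z g\,q_z^{-2}\,\one_{g\mid s_1p_z+s_2q_z}\,\one_{(z,s)\text{ has no defects}}\ \cK^kf(z,s).
\]
Since $q_z^2\ge g$, the bound \eqref{eq:lattice} shows that this is
\begin{equation}\label{eq:farey}
\ll\log X\cdot\Av_s\sup_x|\cK^kf(x,s)|\ll\|\cK^kf\|\log X .
\end{equation}

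We now choose $\Theta$ so as to obtain a Lebesgue integral. Let $k'$ be least with $2^{k'\ell}\ge8P^2$. Let $v_n$ be the least second coordinate of an $n$-defect of $(x,s)$, or $\infty$. Put $\Theta(x,s)=1$ if $(x,s)$ survives $k'$ blocks, and $\Theta(x,s)=\prod_n\varrho(v_n/n)$ otherwise. For irrational $\xi=M(x)$ put $K(\xi)=q_M'x+q_M$, which does not depend on $\tau$. We claim that
\begin{equation}\label{eq:theta}
\one_{\xi\text{ alive}}\,\Theta(x,s)=\prod_{n\in\tau}Z_{K(\xi)}(n\xi)+O(P^{-2}).
\end{equation}
If $\xi$ is not alive, the product vanishes by \eqref{eq:alive}. If $\xi$ is alive and survives $k'$ more blocks, then \eqref{eq:alive} for the longer word gives $q_*(n\xi)\ge4q_M$, so the product is $1$. In the remaining case use \eqref{eq:near} and \eqref{eq:size}. Each defect has $q/K(\xi)=v_2/n+O(1/v_2)$ and $q/K(\xi)\le3v_2/n$. Hence $\varrho(q/K(\xi))=\varrho(v_2/n)+O(1/n)$. Taking the minimum over defects proves \eqref{eq:theta}.

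Consequently
\[
\int\Theta\,\cK^kf=\sum_{u\text{ good}}\int_{I_u}\prod_{n\in\tau}(VZ_{K(\xi)})(n\xi)\,d\xi+O(P^{-2}).
\]
Discard the set where $K(\xi)>X$, and round $K(\xi)$ to a power of $1+X^{-\eta}$. This costs $O(X^{-\eta})$ and leaves $O(X^\eta\log X)$ level sets, all independent of $\tau$. For $K\le2X$ the function $VZ_K$ has variation $O(X^2)$. Lemma \ref{lem:dilate} therefore gives
\[
\Av_\tau\Big|\int\Theta\,\cK^kf\Big|\ll X^{-\eta}\log X .
\]

Since $\ell\asymp\log A$, we have $A^{-k/13}\ll X^{-\theta_1}$ for an absolute $\theta_1>0$. Choose $\eta_0=\min(10^{-3},\theta_1/20)$, so that $A^{-k/13}\|f\|\ll X^{-\eta}$. Finally, $2^{k'}\ll P^{2/\ell}\le X^{\eta/10}$ when $A\ge A_0(\eta)$. Now \eqref{eq:goal} follows from \eqref{eq:farey} and Proposition \ref{prop:forget}. \qed

\section{Error Term Analysis: Pairs of Prefixes}\label{sec:pairs}
Let $H\ge N^{1/4}$, and put
\[
X=2AH^2,\qquad \sigma=X^{\eta_0/1000},\qquad \kappa=10^{-6}\eta_0 .
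\]
Then $T^{300}\le\sigma$. For $x\in\Z^2$ with $x_1<H\le x_2$, let $\alpha(x)$ be the number of words with letters at most $A$ and bottom row $x$. Put $\alpha(x)=0$ elsewhere. Thus $\alpha\le2$, and $\alpha$ is supported on primitive vectors with $x_1\asymp x_2\asymp H$.

Cover the support by half-open squares $B$ of the grid $HT^{-4}\Z^2$, with centres $x_B$, and write $\alpha(B)=\sum_{x\in B}\alpha(x)$. Call $B,B'$ \textbf{separated} if
\[
D_{BB'}:=|\det(x_B,x_{B'})|\ge X/T .
\]

For nonparallel primitive $x,x'$, choose $x^*\in\Z^2$ with $\det(x,x^*)=-\operatorname{sgn}\det(x,x')$. Then
\begin{equation}\label{eq:cD}
x'=cx-Dx^*,\qquad D=|\det(x,x')|,\qquad (c,D)=1 .
\end{equation}
The class $c\bmod D$ depends only on $(x,x')$. Interchanging $x$ and $x'$ inverts it. Let $R(c,D)$ be the sum of $\alpha(x)\alpha(x')$ over the pairs in $B\times B'$ with invariants $D$ and $c \bmod D$.

\begin{proposition}\label{prop:pairs}
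Let $A$ be large and let $B,B'$ be separated. Then $R(c,D)\ll T$. There is a function $0\le\Omega(D)\ll T$, supported on $D=D_{BB'}(1+O(T^{-3}))$ and constant on consecutive intervals of length $X\sigma^{-27}$, such that for all $g\le X^{3/4}$,
\begin{equation}\label{eq:pairs}
\sum_{g\mid D}\ \max_{\chi\bmod D}\Big|\sum_{c\bmod D}\chi(c)\big(R(c,D)-\Omega(D)\big)\Big|\ll\frac{X^2}{g\sigma}.
\end{equation}
Moreover,
\begin{equation}\label{eq:mass}
\sum_D\Omega(D)=\big(1+O(T^{-3})\big)\,\zeta(2)\,\frac{\alpha(B)\alpha(B')}{D_{BB'}}+O(XT/\sigma).
\end{equation}
\end{proposition}

\begin{proof}
Only $X/T\ll D\le X$ occur. If $D(\xi x-x^*)\in B'$, then $|\xi-x_2^*/x_2|\ll T/X$. For a given $\xi \bmod 1$ this holds for $O(T)$ primitive $x\in B$. So $R\ll T$, and the functions $V$ below are also $O(T)$. We divide them by this bound when applying Theorem \ref{thm:char}.

Subdivide $B$ into equal small squares of side $\asymp H\sigma^{-25}$. On each, let $\bar\alpha$ be the mean of $\alpha$ over its primitive points. We split the weight of $x$ as $(\alpha-\bar\alpha)+\bar\alpha$.

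\textbf{Step 1: the weight $\alpha-\bar\alpha$.} Split the $D$ into intervals of length $X/\sigma^2$. On each one fix a point $D_0$, and replace the condition $x'\in B'$ by $(D_0/D)x'\in B'$. This affects only those $x'$ within $O(HT/\sigma^2)$ of the boundary of $B'$. By \eqref{eq:lattice}, each $x'$ has $O(X/g)$ partners $x$ with $g\mid D$. So the total error is $O(X^2T/(g\sigma^2))$.

The weight $\alpha(x')$ is a sum of two indicators, one for each convention, saying that $x_1'/x_2'$ has no bad convergent. We treat them separately. Let $\omega=\omega_x(\xi)$ be the ratio of the first coordinate of $\xi x-x^*$ to the second. Let $V$ be the periodization of
\[
\sum_{x\in B\text{ primitive}}(\alpha-\bar\alpha)(x)\,\one_{D_0(\xi x-x^*)\in B'}\,\one_{\omega\text{ has no bad convergent with denominator}\le X^{0.025}} .
\]
It has $O(X^{1.05})$ discontinuities.

Consider one nonzero term, with $\omega$ irrational or of denominator $\gg H$. The map $\omega\mapsto\xi$ is unimodular. It sends $a/b$ to a fraction with denominator $b|x_1-x_2a/b|$, and $H/T\ll|x_1-x_2\omega|\ll H$. Take two consecutive convergents of $\omega$ with denominators $\asymp X^{0.01}$. The ratio of these denominators is at least $1+1/(A+2)$. So their images satisfy \eqref{eq:HW}, and have denominators below $X^{0.52}$. From there on, $\omega$ and $\xi$ have the same complete quotients. Convergents with $b>X^{0.025}$ have images with denominators above $X^{0.52}$.

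It follows that $q_*(\xi)=|x_1b_*-x_2a_*|$, where $a_*/b_*$ is the first bad convergent of $\omega$, and that $q_*(\xi)=\infty$ if there is none. In particular, the modified count of pairs is exactly $(VZ)(c/D)$.

To bound $\int VZ_K$, change variables to $\omega$ in each term. For fixed $\omega$, we then sum $\alpha-\bar\alpha$ over the primitive $x\in B$ in a strip, with the weight
\[
(x_1-x_2\omega)^{-2}\varrho\big(|x_1b_*-x_2a_*|/K\big).
\]
This weight is $O(T^2/H^2)$ and varies by $O(T^3H^{-2}\sigma^{-25})$ on a small square. The sum of $\alpha-\bar\alpha$ over the primitive points of a small square is zero. The small squares that meet the edges of the strip contain $O(H^2\sigma^{-25})$ points. Hence $\int VZ_K\ll T^3\sigma^{-25}$.

Apply Theorem \ref{thm:char} with $X^\eta=\sigma^{24}$. The $O(\sigma^2)$ intervals contribute $\ll\sigma^2T\sigma^{-24/5}X^2/g$ in total, which is acceptable.

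\textbf{Step 2: the weight $\bar\alpha$.} Interchange $x$ and $x'$, and use intervals of length $X\sigma^{-27}$. Replace $(\bar\alpha\one_B)(x)$ by $(\bar\alpha\one_B)(D_0x/D)$. This affects only those $x$ within $O(HT\sigma^{-27})$ of the edges of the small squares. It again costs $O(X^2T/(g\sigma^2))$. The count is now $V(\bar c/D)$, where $V$ is the periodization of
\[
\sum_{x'\in B'}\alpha(x')\,(\bar\alpha\one_B)\big(D_0(\xi x'-x'^*)\big).
\]
This function has $O(X\sigma^{25})$ discontinuities. On the interval in question, put $\Omega(D)=\int_0^1V$. The free case of Theorem \ref{thm:char}, applied to $V-\Omega$ with $\eta=\eta_0$, gives a total $\ll\sigma^{27}T\sigma^{-200}X^2/g$. This proves \eqref{eq:pairs}.

Finally, take $g=1$ and the principal character in \eqref{eq:pairs}. This gives
\[
\alpha(B)\alpha(B')=\sum_D\varphi(D)\Omega(D)+O(X^2/\sigma).
\]
The mean of $\varphi(D)/D$ on each of our intervals is $1/\zeta(2)+O(X^{-1/2})$, and \eqref{eq:mass} follows.
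\end{proof}

\section{Error Term Analysis: Proof of Theorem \ref{thm:E}}\label{sec:disp}

\subsection{Choice of Parameters}
Let $E_0\subset[N_0,N_0+N/T^4]$. Choose $g$ to maximize $g^{1/10}|E_0\cap g\Z|$, and put $E=E_0\cap g\Z$. Then $N^{1/2}T^{-5}g^{-1/10}\le|E|\ll N/g$, so $g\le N^{0.56}$. Also $|E\cap ge\Z|\le e^{-1/10}|E|$ for every $e\ge1$. With the divisor bound, this gives
\begin{equation}\label{eq:gcd}
\#\{(d,d')\in E^2:\gcd(d,d')>gT^{180}\}\le\sum_{e>T^{180}}|E\cap ge\Z|^2\ll N^\eps T^{-18}|E|^2 .
\end{equation}
Take $H=(Ng)^{1/4}T^3$ and $L=N/H$, with $X=2AH^2$ as before. Then
\begin{equation}\label{eq:param}
g\le X^{3/4},\qquad X\le N^{0.79},\qquad N\ll X|E|/T,\qquad X/g\ll T^{11}|E| .
\end{equation}

Let $\beta$ be the indicator of the primitive $y$ for which $y_1/y_2$ is counted by $r(y_2)$. Cut each expansion at its first denominator that is at least $H$. For $n\asymp N$ this gives
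\[
r(n)=\sum_{\ip xy=n}\alpha(x)\beta(y),
\]
and only $y_1\asymp y_2\asymp L$ occur. Fix a smooth $W\ge0$, compactly supported in the open positive quadrant, with $W(y/L)\ge1$ for these $y$. Put
\[
\psi^\flat=\zeta(2)\sum_{d\in E}\frac{\varphi(d)}d\Upsilon_d,\qquad \psi=\one_E-\psi^\flat,\qquad \Phi=\sum_{d\in E}\frac{\varphi(d)}d .
\]
By Cauchy--Schwarz, $\sum_{d\in E}\cE_N(d)=\sum_nr(n)\psi(n)\ll L\,\mathcal V^{1/2}$, where
\[
\mathcal V=\sum_{x,x'}\alpha(x)\alpha(x')\sum_{y\text{ primitive}}W(y/L)\,\psi(\ip xy)\,\psi(\ip{x'}y).
\]
It therefore suffices to prove
\begin{equation}\label{eq:V}
\mathcal V\ll N^\eps|E|^2X/T .
\end{equation}

\subsection{The Local Count}
In the notation \eqref{eq:cD}, put $d=\ip xy$ and $b=\ip{x^*}y$. Then $\ip{x'}y=cd-Db$, and $y$ is primitive exactly when $(b,d)=1$. For $(c,D)=1$, let $\iota_{d,d'}(c,D)$ be $1$ if $cd-Db=d'$ for some $b$ coprime to $d$, and $0$ otherwise. Put $\nu_{d,d'}(D)=\sum_{(c,D)=1}\iota_{d,d'}(c,D)$, the sum being over $c\bmod D$.

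\begin{lemma}\label{lem:nu}
Let $d,d'\in E$ and $e=\gcd(d,d')$. Then $\nu_{d,d'}(D)\le e\,\one_{e\mid D}$. For any interval $J\subset(0,\infty)$,
\[
\sum_{D\in J}\nu_{d,d'}(D)=\frac{\varphi(d)\varphi(d')}{dd'}|J|+O(eN^\eps).
\]
\end{lemma}

\begin{proof}
A solution forces $\gcd(d,D)=e$, and then $cd\equiv d'\pmod D$ has $e$ solutions. This gives the first claim.

Next, $\nu$ counts the solutions $(b,c)$ of $cd-bD=d'$ with $(b,d)=(c,D)=1$, modulo translation by $(d,D)$. Remove the two coprimality conditions by M\"obius inversion, with divisors $h\mid d$ and $h'\mid D$. Necessarily $hh'\mid d'$. The resulting count is $e_1\one_{e_1\mid d'/(hh')}$, where $e_1=\gcd(d/h,D/h')$. Detect the value of $e_1$ by one more inversion. This writes $\nu$ as a combination of $O(N^\eps)$ functions $\one_{m\mid D}$, with coefficients of size at most $e$.

It remains to find the mean value. For each of the $\varphi(d)$ classes $b$, the solutions $(c,D)$ lie on a line, with $D$ increasing in steps of $d$. A proportion $\varphi(d')/d'$ of them are primitive.
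\end{proof}

\subsection{Squares That Are Not Separated}
Here $D\ll X/T$. We bound the four terms of $\psi\otimes\psi$ separately.

In the term $\one_E\otimes\one_E$, the diagonal $x=x'$ contributes $\ll X|E|L/H\ll|E|N$. This is acceptable by \eqref{eq:param}. Off the diagonal, fix $d,d',D$ and $c\bmod D$. These determine $b/d\bmod1$, and
\[
|b/d-x_2^*/x_2|=y_1/(dx_2)\ll H^{-2}.
\]
So there are $O(1)$ choices for $x$, and then $O(1)$ for $y$ and $x'$. By Lemma \ref{lem:nu}, the total is
\[
\ll\sum_{d,d'}\sum_{D\ll X/T}\nu_{d,d'}(D)\ll|E|^2X/T .
\]

In the other terms we may assume that $\psi^\flat(\ip{x'}y)$ is a factor. It is $O(|E|T^4/N)$. For fixed $x$ and $y$, it confines $x'$ to a parallelogram with $O(X/T^5)$ lattice points. Also $\sum_{x,y}\alpha(x)W(y/L)(\one_E+\psi^\flat)(\ip xy)\ll|E|N$. The total is again $O(|E|^2X/T)$.

\subsection{Separated Squares}
Let $y_{BB'}$ solve $\ip{x_B}y=\ip{x_{B'}}y=N_0$. Any $y$ for which $\ip xy$ and $\ip{x'}y$ are $N_0+O(N/T^4)$ satisfies $y=y_{BB'}+O(L/T^2)$. So $W(y/L)=W_{BB'}+O(T^{-2})$, where $W_{BB'}=W(y_{BB'}/L)$. We show that each of the four terms of $\psi\otimes\psi$, taken without its sign, contributes
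\begin{equation}\label{eq:common}
\zeta(2)\Phi^2\sum_{B,B'\text{ separated}}W_{BB'}\frac{\alpha(B)\alpha(B')}{D_{BB'}}+O(N^\eps|E|^2X/T).
\end{equation}
The main terms then cancel, and \eqref{eq:V} follows.

For any integer $d\asymp N$, M\"obius inversion gives
\[
\sum_{(b,d)=1}\psi^\flat(cd-Db)=\frac{\varphi(d)}d\,\frac{\zeta(2)\Phi}D+O(|E|T^4N^{\eps-1}).
\]
We also have $\sum_d\psi^\flat(d)\varphi(d)/d=\Phi(1+O(N^{-1/2}))$. These two formulas give \eqref{eq:common} for the three terms involving $\psi^\flat$.

For $\one_E\otimes\one_E$, note that there are $O(T^{16})$ pairs of squares. By \eqref{eq:mass}, it suffices to show for each separated pair that
\begin{equation}\label{eq:last}
\sum_{d,d'\in E}\sum_D\sum_{(c,D)=1}R(c,D)\,\iota_{d,d'}(c,D)=\Phi^2\sum_D\Omega(D)+O(N^\eps|E|^2XT^{-17}).
\end{equation}
Only multiples $D$ of $g$ occur on the left, by Lemma \ref{lem:nu}.

With $\Omega(D)$ in place of $R(c,D)$, this follows from Lemma \ref{lem:nu}. Indeed, the pairs $(d,d')$ counted in \eqref{eq:gcd} contribute $O(TX)$ each. Every other pair gives an error $O(T\sigma^{27}gT^{180}N^\eps)$, which is $O(XT^{-17})$ by \eqref{eq:param}.

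It remains to bound the left side of \eqref{eq:last} with $R-\Omega$ in place of $R$. Let
\[
C(D)=\#\{(d,d')\in E^2:\ d\equiv d'\bmod D\}.
\]
By the divisor bound, $\sum_D(C(D)-|E|)\ll N^\eps|E|^2$. Hence
\begin{equation}\label{eq:CD}
C(D)\le|E|+T^{200}|E|^2g/X\ll T^{200}|E|^2g/X
\end{equation}
for all but $O(N^\eps XT^{-200}/g)$ values of $D$. On those values we use $R,\Omega\ll T$, Lemma \ref{lem:nu} and \eqref{eq:gcd}. They contribute
\[
\ll N^\eps T|E|^2\big(gT^{180}\cdot XT^{-200}/g+XT^{-18}\big)\ll N^\eps|E|^2XT^{-17}.
\]

Now let $D$ satisfy \eqref{eq:CD}. For $a\in\Z/D\Z$, put $u_h(a)=\#\{d\in E: h\mid d,\ d/h\equiv a\}$. Removing the primitivity of $y$ gives
\[
\sum_{d,d'\in E}\iota_{d,d'}(c,D)=\sum_h\mu(h)\sum_{a\bmod D}u_h(a)u_h(ca),
\qquad\sum_h\sum_a u_h(a)^2\ll N^\eps C(D).
\]
The unitary action of $(\Z/D\Z)^\times$ on $\ell^2(\Z/D\Z)$ is a direct sum of characters. Therefore $D$ contributes
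\[\ll N^\eps C(D)\max_\chi\Big|\sum_c\chi(c)\big(R(c,D)-\Omega(D)\big)\Big| .
\]
By \eqref{eq:CD} and Proposition \ref{prop:pairs}, the sum over these $D$ is $O(N^\eps|E|^2XT^{200}/\sigma)$. Since $\sigma\ge T^{300}$, this proves \eqref{eq:last}, and with it Theorem \ref{thm:E}. \qed

\end{document}
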